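\documentclass{report}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{proposition}{Proposition}[chapter]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\supp}{\operatorname{supp}}

\title{Vertex Degrees of Topological Expanders\\ and Essential Complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study simplicial complexes of arbitrary size in which every vertex has at most $D$ neighbours. We prove that such a complex has an open cover of multiplicity $O(\log^3 D)$ by sets of radius two. Therefore $d$-dimensional topological expanders have vertex degree at least $\exp(c\,d^{1/3})$, and degrees polynomial in the dimension are impossible. We also prove that the map from a finite complex of this kind to its $q$-th Postnikov section factors through a complex of dimension $O_q(\log^2 D)$. Therefore every triangulation of an essential $n$-manifold, or of complex projective $n$-space, has a vertex with at least $\exp(c\sqrt n)$ neighbours. For real projective space the exponent $1/2$ is best possible.

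\bigskip\hrule\bigskip

\noindent 2020 Mathematics Subject Classification: Primary 05E45, 57Q15; Secondary 53C23, 55M30, 05D40

\medskip
\noindent Keywords: topological expander, overlap property, Urysohn width, triangulation, vertex degree, essential manifold, cup length, Morse index
\end{abstract}

\chapter*{Introduction}

The \emph{degree} of a simplicial complex is the largest number of edges which meet at one vertex. A bound on the degree restricts the local structure of a complex and leaves its size free. In each fixed dimension this is a mild restriction. Every closed smooth manifold has a triangulation whose degree is bounded in terms of the dimension alone. There are also \emph{topological expanders} of bounded degree in every dimension $d$. These are arbitrarily large finite complexes for which every continuous map to $\bbR^d$ sends a fixed proportion of the $d$-simplices over one point. Gromov \cite{Gromov2010} asked whether they exist, and they were found by Kaufman, Kazhdan and Lubotzky \cite{KKL} for $d=2$, and by Evra and Kaufman \cite{EK} in general.

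The degrees in these constructions grow at least exponentially with the dimension. The evident obstruction is much weaker: a $d$-simplex forces degree $d$. The number of neighbours needed to make a vertex link a sphere is also linear in $d$, as the cross-polytope shows. This leaves the following problem.

\medskip
\emph{Do there exist $d$-dimensional topological expanders whose degree is bounded by a polynomial in $d$?}
\medskip

We show that the answer is negative. The reason is a property of all complexes, finite or not. A complex of degree $D$ can be mapped to a complex of dimension $O(\log^3 D)$ so that each fibre stays within distance two of a vertex (Theorem \ref{width}). It follows that topological expanders have degree at least $\exp(c\,d^{1/3})$ (Corollary \ref{expanders}).

There is a parallel problem for a single space with large topology, such as a projective space or a closed aspherical manifold. Here one may hope to lower the degree by using very many vertices.

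\medskip
\emph{Do there exist triangulations of essential $n$-manifolds, with any number of vertices, whose degree is bounded by a polynomial in $n$?}
\medskip

Again the answer is negative. We prove that the canonical map from a finite complex of degree $D$ to its $q$-th Postnikov section factors through dimension $O_q(\log^2 D)$ (Theorem \ref{postnikov}). The resulting lower bound for the degree is $\exp(c\sqrt n)$ (Corollary \ref{manifolds}). It applies to simply connected manifolds with long cup products as well.

The second theorem is optimal up to a factor $(\log\log D)^2$. We do not determine the optimal exponent in the first theorem. We only show that it lies between $1$ and $3$.

\paragraph{Earlier work and related ideas}
The dependence of the degree of high-dimensional expanders on their dimension was studied systematically by Dikstein and Hopkins \cite{DH}. They count the top-dimensional faces at a vertex, and their lower bounds rest on spectral expansion of the links. We assume only the overlap property, and we count edges. For the various notions of expansion see \cite{Lubotzky}. We know of no earlier superlinear lower bound in our setting.

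For triangulations, attention has centred on the total number of vertices. Arnoux and Marin \cite{AM} proved a quadratic lower bound for $\bbR P^n$. Adiprasito, Avvakumov and Karasev \cite{AAK} constructed triangulations with $\exp(O(\sqrt n\log n))$ vertices. Avvakumov, Balitskiy, Hubard and Karasev \cite{ABHK} asked whether an $n$-essential complex can have polynomially many vertices. For $\bbR P^n$ this was recently excluded by a superpolynomial lower bound \cite{FHMNV}, which is the closest predecessor of our second theorem. A bound on the number of vertices says nothing about the degree. The local estimates of \cite{ABHK}, which follow the methods of Guth \cite{Guth} and Papasoglu \cite{Papasoglu}, give a vertex whose degree is linear in $n$. Small bounds on the degree in dimension three go back to Cooper and Thurston \cite{CT}.

Our proofs combine several known devices. Covers defined by random heights come from Linial and Saks \cite{LS} and from Miller, Peng and Xu \cite{MPX}. Approximating a point of a simplex by an average of few vertices is Maurey's method \cite{Pisier}. Replacing points by probability measures is the basis of Gromov's smoothing \cite{Gromov1982} and of the work of Besson, Courtois and Gallot \cite{BCG}. The function in Chapter \ref{ch:essential} is a mean-field free energy, and the role of the Hilbert--Schmidt norm of the interaction is familiar in that subject, see \cite{JKM}. Bounding a homotopy dimension by Morse indices is the argument of Andreotti and Frankel \cite{AF}. Lemma \ref{retraction} is a variant of the random cone construction of \cite{Gromov2010}.

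\paragraph{Plan of the article}
Chapter \ref{ch:width} constructs the cover of small multiplicity and applies it to expanders and to metric spaces. Chapter \ref{ch:essential} proves the factorization theorem and applies it to manifolds. The two chapters are independent.

\subsection*{Notation}

\paragraph{Complexes}\hspace{1ex}\newline
$X$, a connected simplicial complex with vertex set $V$, identified with its geometric realization\\
$D\ge2$, an upper bound for the degree of $X$, and $\Delta=D+1$\\
$d(y,z)$, the edge-path distance on $V$\\
$B(o,r)$, the set of vertices at distance at most $r$ from $o$; it has at most $\Delta^r$ elements\\
$x_v$, the barycentric coordinates of $x\in X$\\
$\supp x=\{v\mid x_v>0\}$, the vertex set of the smallest simplex containing $x$

\paragraph{Covers and constants}\hspace{1ex}\newline
The \emph{multiplicity} of a cover is the largest number of members with a common point.\\
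$c$, $C$, positive absolute constants, which may change from one statement to the next\\
$\log$, the natural logarithm

\chapter{Covers of Small Multiplicity}\label{ch:width}

In this chapter $X$ may be infinite. We attach an integer height to each vertex and let the vertices compete for the points of $X$. For suitable heights few vertices come close to winning at any one point. This gives the main result of the chapter.

\begin{theorem}\label{width}
Let $X$ be a simplicial complex of degree at most $D$. Then $X$ has an open cover $(U_y)_{y\in V}$ of multiplicity at most $C\log^3D$ with the following property: if $x\in U_y$, then $\supp x$ meets $B(y,1)$.
\end{theorem}

The components of a complex may be covered separately, so our convention that $X$ is connected is harmless.

\section{Heights and their covers}

\paragraph{Three probabilistic estimates}
We use the following standard facts, see \cite{AS,Hoeffding}.
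\begin{itemize}
\item[i)] (Hoeffding) Let $Z$ be the average of $s$ independent copies of a random variable with values in an interval of length one. Then $\Prob(|Z-\mathbb{E}Z|\ge u)\le2e^{-2su^2}$.
\item[ii)] (Chernoff) Let $Z$ be a sum of independent $\{0,1\}$-valued variables with $\mathbb{E}Z\ge a$. Then $\Prob(Z\le a/2)\le e^{-a/8}$.
\item[iii)] (Local lemma) Consider finitely many events of probability at most $\eta$. Assume that each is mutually independent of all the others except for at most $b-1$ of them. If $e\eta b\le1$, then with positive probability none of them occurs.
\end{itemize}

\paragraph{The cover of a height function}
We put
$$ L=\lceil\log_2\Delta\rceil\,,\qquad M=2L+6\,,\qquad \lambda=M+1\;. $$
A \emph{height function} is a map $h:V\to\{0,1,\dots,M\}$. For $x\in X$ and $y\in V$ define
$$ f_x(y)=\lambda\sum_{v}x_v\,d(v,y)\,,\qquad m(x)=\sup_{y\in V}\,\bigl(h(y)-f_x(y)\bigr)\;, $$
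and let
$$ U_y=\{\,x\in X\mid h(y)-f_x(y)>m(x)-1\,\}\;. $$

\begin{lemma}\label{local}
The sets $U_y$ form an open cover of $X$. If $x\in U_y$, then $\supp x$ meets $B(y,1)$. In particular, $y\in B(o,2)$ for every $o\in\supp x$.
\end{lemma}
\begin{proof}
For $v\in\supp x$ we have $f_x(v)\le\lambda$. Hence $m(x)\ge-\lambda$. If $x\in U_y$, it follows that
$$ f_x(y)<M+\lambda+1=2\lambda\;. $$
So some $v\in\supp x$ satisfies $d(v,y)\le1$. On the open set $\{x\mid x_o>0\}$ the supremum $m(x)$ is therefore a maximum over the finite set $B(o,2)$. Thus $m$ is continuous, the $U_y$ are open, and they cover $X$.
\end{proof}

Let $k$ be a positive integer, to be chosen later. For a vertex $o$ we let $\cA_o$ denote the following condition on $h$:

\medskip
\emph{Some point $x$ with $x_o>0$ lies in at least $k$ of the sets $U_y$.}
\medskip

\noindent By Lemma \ref{local}, this condition depends only on the restriction of $h$ to $B(o,2)$.

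\paragraph{Reduction to finitely many tests}
We fix $o$ and write $B=B(o,2)$. For a function $g:B\to\bbR$ and $t\in\bbZ$ we put
$$ N_g(t)=\#\{\,y\in B\mid h(y)-g(y)>t\,\}\;. $$
Let $s=10\lambda^2$, and let $\mathcal{G}$ be the set of all functions on $B$ of the form
$$ g(y)=\frac{\lambda}{s}\sum_{i=1}^s d(v_i,y)\,,\qquad v_1,\dots,v_s\in B(o,1)\;. $$
It has at most $\Delta^s$ elements and does not depend on $h$. The next lemma shows that $\cA_o$ forces a steep drop in one of the counting functions $N_g$.

\begin{lemma}\label{tests}
If $h$ satisfies $\cA_o$, then there exist $g\in\mathcal{G}$ and an integer $t$ with $-3\lambda-4\le t\le M-2$ such that
\begin{equation}\label{drop}
N_g(t-1)\ge k/2\qquad\text{and}\qquad N_g(t+5)\le2^{-8}N_g(t-1)\;.
\end{equation}
\end{lemma}
\begin{proof}
Let $x$ be a point as in $\cA_o$. We write $f=f_x$, $N=N_f$ and $m_0=\lceil m(x)\rceil$. Then $m_0\le M$, $N(m_0)=0$ and $N(m_0-2)\ge k$.

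Put $A=2^{10}$. Choose an integer $j\ge0$ for which $A^{-j}N(m_0-2-4j)$ is maximal, and put
$$ t=m_0-2-4j\,,\qquad n=N(t)\;. $$
Then $n\ge k$, and
\begin{equation}\label{maximal}
N(t+4)\le n/A\,,\qquad N(t-4i)\le A^in\quad(i\ge0)\;.
\end{equation}
Both inequalities follow from maximality, except for the first one when $j=0$. In that case $N(t+4)=0$. Since $h-f\ge-3\lambda$ on $B$, the function $N$ is constant below $-3\lambda$. The first inequality therefore implies $t+4\ge-3\lambda$. So $t$ lies in the required range.

Now choose $v_1,\dots,v_s$ independently with distribution $(x_v)$, and let $g\in\mathcal{G}$ be the corresponding function. The expectation of $g(y)$ is $f(y)$. The vertices of $\supp x$ are pairwise adjacent, so their distances to $y$ lie in an interval of length one. By Hoeffding's inequality,
$$ \Prob\bigl(|g(y)-f(y)|\ge u\bigr)\le2e^{-20u^2}\;. $$
Let $W_1$ be the number of $y\in B$ with
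$$ h(y)-f(y)>t\quad\text{and}\quad h(y)-g(y)\le t-1\;. $$
Let $W_2$ be the number of $y\in B$ with
$$ h(y)-f(y)\le t+4\quad\text{and}\quad h(y)-g(y)>t+5\;. $$
Then $\mathbb{E}W_1\le2e^{-20}n$. To estimate $W_2$, sort the vertices according to the integer $i\ge0$ for which
$$ t-4i<h(y)-f(y)\le t+4-4i\;. $$
By \eqref{maximal}, at most $A^in$ vertices belong to $i$. Such a vertex is counted by $W_2$ only if $f(y)-g(y)>1+4i$. Hence
$$ \mathbb{E}W_2\le2n\sum_{i\ge0}A^ie^{-20(1+4i)^2}\le3e^{-20}n\;. $$
Since $5e^{-20}<1/A$, some $g\in\mathcal{G}$ satisfies $W_1+W_2\le n/A$. For this $g$ we obtain
$$ N_g(t-1)\ge n-W_1\ge n/2\,,\qquad N_g(t+5)\le N(t+4)+W_2\le2n/A\;. $$
This implies \eqref{drop}.
\end{proof}

\paragraph{Random heights}
We now choose the values $h(y)$ independently, with
$$ \Prob\bigl(h(y)\ge j\bigr)=2^{-j}\qquad(j=0,1,\dots,M)\;. $$
Such heights make a drop as in \eqref{drop} unlikely.

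\begin{proposition}\label{probability}
For every vertex $o$,
$$ \Prob(\cA_o)\le2^{-k/4}+5\lambda\,\Delta^{10\lambda^2}\exp(-2^{-11}k)\;. $$
\end{proposition}
\begin{proof}
Let $Z$ be the number of $y\in B$ with $h(y)\ge M-5=2L+1$. Its expectation is at most $\Delta^22^{-2L-1}\le1/2$. A union bound over the $r$-element subsets of $B$ gives $\Prob(Z\ge r)\le2^{-r}$ for every positive integer $r$. Hence $\Prob(Z\ge k/4)\le2^{-k/4}$.

There are at most $5\lambda\Delta^s$ pairs $(g,t)$ in Lemma \ref{tests}. We fix one of them. It is enough to show that \eqref{drop} and $Z<k/4$ hold together with probability at most $\exp(-2^{-11}k)$.

Consider the random set
$$ S=\{\,y\in B\mid h(y)>t-1+g(y)\,\}\;, $$
which has $N_g(t-1)$ elements. Call a vertex $y$ \emph{regular} if $t+5+g(y)<M$. This property does not depend on $h$. An irregular vertex in $S$ has $h(y)>M-6$, so it is counted by $Z$. Therefore, if \eqref{drop} holds and $Z<k/4$, then $|S|\ge k/2$ and at least half of the elements of $S$ are regular.

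We condition on a value of $S$ with these two properties. The heights remain independent. Let $y\in S$ be regular, and let $b$ be the least integer greater than $t-1+g(y)$. Then $b+6\le M$, and so
$$ \Prob\bigl(h(y)\ge b+6\mid h(y)\ge b\bigr)\ge2^{-6}\;. $$
The event $h(y)\ge b+6$ means that $y$ is counted by $N_g(t+5)$. Thus $N_g(t+5)$ is, conditionally, a sum of independent $\{0,1\}$-valued variables with expectation at least $2^{-7}|S|$. By Chernoff's inequality, the conditional probability of $N_g(t+5)\le2^{-8}|S|$ is at most
$$ \exp(-2^{-10}|S|)\le\exp(-2^{-11}k)\;. $$
The proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{width}]
Since $\lambda=O(\log D)$, we can choose $k\le C\log^3D$ so that the bound in Proposition \ref{probability} is at most $1/(e\Delta^4)$. The event $\cA_o$ is mutually independent of the events $\cA_{o'}$ with $o'\notin B(o,4)$, and $|B(o,4)|\le\Delta^4$. By the local lemma, any finite collection of the events $\cA_o$ is avoided by some height function.

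The space $\{0,\dots,M\}^V$ is compact, and each $\cA_o$ depends on finitely many coordinates. Hence one height function avoids all of the $\cA_o$. Its cover has multiplicity less than $k$, and Lemma \ref{local} gives the remaining assertions.
\end{proof}

\begin{remark}
The exponent $3$ cannot be replaced by a number smaller than $1$. The standard triangulation of $\bbR^n$ with vertex set $\bbZ^n$ has degree $2^{n+1}-2$. By Lebesgue's covering theorem, every open cover of $\bbR^n$ by uniformly bounded sets has multiplicity at least $n+1$.
\end{remark}

\section{Applications}

A partition of unity subordinate to the cover $(U_y)$ defines a map from $X$ to the nerve of this cover. We record its properties.

\begin{corollary}\label{nerve}
A complex $X$ of degree at most $D$ admits a continuous map to a simplicial complex of dimension less than $C\log^3D$, such that each fibre is contained in one of the sets $U_y$. All simplices which meet a given fibre have their vertices in a single ball $B(y,2)$.
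\end{corollary}
\begin{proof}
Only the last statement needs comment. A simplex which contains a point $x\in U_y$ contains $\supp x$. So one of its vertices lies in $B(y,1)$, and all of them lie in $B(y,2)$.
\end{proof}

\paragraph{Topological expanders}
We recall the definition from \cite{Gromov2010}.

\begin{definition}
A sequence of finite $d$-dimensional complexes $X_i$ is a family of \emph{topological expanders} if the number of $d$-simplices of $X_i$ tends to infinity, and if there exists $\kappa>0$ with the following property. For all $i$ and every continuous map $X_i\to\bbR^d$, some point of $\bbR^d$ lies in the images of at least a proportion $\kappa$ of the $d$-simplices.
\end{definition}

\begin{corollary}\label{expanders}
Let $(X_i)$ be a family of $d$-dimensional topological expanders of degree at most $D$. Then
$$ D\ge\exp(c\,d^{1/3})\;. $$
The constant $c$ is absolute. In particular, it does not depend on $\kappa$.
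\end{corollary}
\begin{proof}
Let $k\le C\log^3D$ bound the multiplicity in Theorem \ref{width}, and assume that $d\ge2k-1$. A finite complex of dimension at most $k-1$ embeds in $\bbR^{2k-1}\subseteq\bbR^d$. By Corollary \ref{nerve}, there is then a continuous map $X_i\to\bbR^d$ such that each point lies in the images of at most $2^{\Delta^2}$ simplices. This bound does not depend on $i$, which contradicts the definition. Hence $d<2k-1\le2C\log^3D$.
\end{proof}

\begin{remark}
Bounded-degree families of $\mathbb{F}_2$-coboundary expanders or cosystolic expanders, with expansion in all degrees below $d$, have the overlap property \cite{Gromov2010,DKW}. The corollary therefore applies to them too.
\end{remark}

\paragraph{Covers of metric spaces}
Theorem \ref{width} also bounds the Urysohn width of a metric space in terms of its local complexity at a single scale.

\begin{corollary}\label{metric}
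Let $Y$ be a metric space with an open cover by sets of diameter at most $r$, each of which meets at most $D$ of the others. Then $Y$ admits a continuous map to a simplicial complex of dimension less than $C\log^3D$ whose fibres have diameter at most $3r$.
\end{corollary}
\begin{proof}
Let $(W_v)$ be the given cover. Its nerve $X$ has degree at most $D$. Let $\phi:Y\to X$ be defined by a subordinate partition of unity. If $\phi(z)\in U_y$, then $z$ lies in a set $W_v$ which meets $W_y$. Hence $\phi^{-1}(U_y)$ has diameter at most $3r$. Now compose $\phi$ with the map of Corollary \ref{nerve}.
\end{proof}

\chapter{Essential Complexes}\label{ch:essential}

In this chapter $X$ is finite and $q\ge1$ is fixed. We let
$$ \pi_q:X\longrightarrow P_qX $$
denote the $q$-th Postnikov section. It is obtained from $X$ by attaching cells of dimension at least $q+2$ so as to kill the homotopy groups above degree $q$. In particular, $P_1X$ is the classifying space of the fundamental group.

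\begin{theorem}\label{postnikov}
For every $q\ge1$ there is a constant $C_q$ with the following property. If $X$ is a finite connected complex of degree at most $D$, then $\pi_q$ factors up to homotopy through a finite CW complex of dimension at most $C_q\log^2D$.
\end{theorem}

We regard $X$ as a subcomplex of the simplex $\cP$ of all probability measures on $V$. The proof has two steps. First we extend $\pi_q$ to the set of measures for which a random tuple of vertices is likely to span a simplex. Then we find in this set a sublevel set of a Morse function which contains a copy of $X$ and has only critical points of small index.

\section{Measures which are close to the complex}

We put
$$ p=q+2\,,\qquad A=4p^p\,,\qquad\varepsilon=\tfrac12A^{-p}\;. $$
Let $\mu\in\cP$ and $y_1,\dots,y_i\in V$, where $0\le i\le p$. Choose $y_{i+1},\dots,y_p$ independently with distribution $\mu$. We define $E(y_1,\dots,y_i;\mu)$ as the probability that the set $\{y_1,\dots,y_p\}$ does \emph{not} span a simplex of $X$. For $i=0$ we write $E(\mu)$. This is a polynomial in $\mu$ which vanishes on $X$.

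For a tuple $\mathbf{y}$ of length $i$, the following properties are immediate:
\begin{itemize}
\item[i)] $|E(\mathbf{y};\mu)-E(\mathbf{y};\mu')|\le p\,\|\mu-\mu'\|_1$.
\item[ii)] If $i<p$, then $E(\mathbf{y};\mu)=\sum_z\mu(z)E(\mathbf{y},z;\mu)$.
\item[iii)] If $i\ge1$ and $E(\mathbf{y};\mu)<1$, then $\mathbf{y}$ spans a simplex of $X$.
\end{itemize}
We consider the set
$$ \cP_\varepsilon=\{\,\mu\in\cP\mid E(\mu)\le\varepsilon\,\}\;. $$

\begin{lemma}\label{retraction}
There is a continuous map $\cP_\varepsilon\to P_qX$ whose restriction to $X$ is homotopic to $\pi_q$.
\end{lemma}
\begin{proof}
Subdivide $\cP$ barycentrically until all simplices have $\ell^1$-diameter at most $\varepsilon/p$. Let $T$ be the subcomplex formed by the simplices which meet $\cP_\varepsilon$, together with their faces. It contains a subdivision of $X$. By i), we have $E\le2\varepsilon$ on $T$. Let $\mu_\tau$ denote the barycentre of a simplex $\tau$ of $T$, and put $\varepsilon_j=A^{j+1}\varepsilon$ for $j\ge-1$.

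By induction on $j=0,\dots,q+1$ we choose a vertex $\phi(\tau)\in\supp\mu_\tau$ for each $j$-simplex $\tau$ of $T$, such that
\begin{equation}\label{chain}
E\bigl(\phi(\tau_0),\dots,\phi(\tau_i);\mu_\tau\bigr)\le\varepsilon_j
\quad\text{for all chains }\tau_0\subsetneq\dots\subsetneq\tau_i=\tau\;.
\end{equation}
Let $\tau$ be a $j$-simplex. There are at most $p^p$ chains of proper faces of $\tau$, the empty chain included. Let $\mathbf{y}$ be the image of one of them under $\phi$. It has length at most $j<p$. If the chain is not empty, the induction hypothesis and i) give
$$ E(\mathbf{y};\mu_\tau)\le\varepsilon_{j-1}+\varepsilon\le2\varepsilon_{j-1}\;. $$
For the empty chain we have $E(\mu_\tau)\le2\varepsilon\le2\varepsilon_{j-1}$. Choose $z$ at random with distribution $\mu_\tau$. By ii) and Markov's inequality, $E(\mathbf{y},z;\mu_\tau)$ exceeds $\varepsilon_j$ with probability at most $2/A$. Since $2p^p/A<1$, some $z\in\supp\mu_\tau$ is suitable for all chains. We take it as $\phi(\tau)$.

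Since $\varepsilon_{q+1}=1/2$, it follows from \eqref{chain} and iii) that $\phi$ is a simplicial map from the barycentric subdivision of the $(q+1)$-skeleton of $T$ to $X$. If $\tau$ lies in a simplex of $X$, then $\phi$ maps the vertices of the subdivision of $\tau$ into that simplex. So, on the $(q+1)$-skeleton of the subdivided complex $X$, the map $\phi$ is linearly homotopic to the inclusion.

The homotopy groups of $P_qX$ vanish above degree $q$. Therefore $\pi_q\circ\phi$ extends to $T$, and the homotopy extends over all of $X$. We restrict the extension to $\cP_\varepsilon\subseteq T$.
\end{proof}

\section{A function with small Morse indices}

\paragraph{The free energy}
For $\mu\in\cP$ we consider the mean distance and the entropy,
$$ R(\mu)=\sum_{y,z}d(y,z)\,\mu(y)\mu(z)\,,\qquad H(\mu)=-\sum_y\mu(y)\log\mu(y)\;. $$
We put $\ell=\log(2\Delta)$, so that $\ell\ge\log6$, and define
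$$ \Phi=2\ell R+\frac{4\ell}{\varepsilon}\,E-H\;. $$
This function is continuous on $\cP$ and smooth in the interior. The degree of $X$ enters the proof only through the next lemma.

\begin{lemma}\label{sublevel}
We have $\Phi\le2\ell$ on $X$. If $\Phi(\mu)\le3\ell$, then $R(\mu)\le4$ and $E(\mu)\le\varepsilon$.
\end{lemma}
\begin{proof}
On $X$ we have $R\le1$, $E=0$ and $H\ge0$. This gives the first claim. For every vertex $o$,
$$ \sum_ye^{-\ell d(o,y)}\le\sum_{j\ge0}\Delta^j(2\Delta)^{-j}=2\;. $$
The concavity of the logarithm implies
$$ H(\mu)-\ell\sum_yd(o,y)\mu(y)=\sum_{y\in\supp\mu}\mu(y)\log\frac{e^{-\ell d(o,y)}}{\mu(y)}\le\log2\;. $$
Averaging over $o$ with respect to $\mu$, we get $H\le\ell R+\log2$. Hence $\Phi(\mu)\le3\ell$ implies
$$ \ell R(\mu)+\frac{4\ell}{\varepsilon}\,E(\mu)\le3\ell+\log2\le4\ell\;, $$
and the second claim follows.
\end{proof}

\paragraph{The Hessian}
The function $-H$ is strictly convex. The two other terms of $\Phi$ can destroy convexity in few directions only. We put
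$$ k=\bigl(32+4p^2\varepsilon^{-1/2}\bigr)^2\,\ell^2\;. $$

\begin{proposition}\label{index}
Let $\mu$ be an interior point of $\cP$ with $\Phi(\mu)\le3\ell$. Then every subspace of the tangent space on which the Hessian of $\Phi$ at $\mu$ is negative semidefinite has dimension at most $k$.
\end{proposition}
\begin{proof}
A tangent vector is a function $\xi$ on $V$ with $\sum_y\xi(y)=0$. The Hessian takes the value
\begin{equation}\label{hessian}
\sum_y\frac{\xi(y)^2}{\mu(y)}+\sum_{y,z}\Bigl(4\ell\,d(y,z)+\frac{4\ell}{\varepsilon}\,p(p-1)E(y,z;\mu)\Bigr)\xi(y)\xi(z)\;.
\end{equation}
Since $R(\mu)\le4$, there is a vertex $o$ with $\sum_yd(o,y)\mu(y)\le4$. Consider the Gromov product
$$ G(y,z)=\tfrac12\bigl(d(o,y)+d(o,z)-d(y,z)\bigr)\;. $$
Because $\xi$ has sum zero, we may replace $d(y,z)$ by $-2G(y,z)$ in \eqref{hessian}. We write $\xi=u\mu$, and we introduce the symmetric kernel
$$ K(y,z)=-8\ell\,G(y,z)+\frac{4\ell}{\varepsilon}\,p(p-1)E(y,z;\mu)\;. $$
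Then \eqref{hessian} equals $\langle u,u\rangle+\langle u,Ku\rangle$, where $K$ acts as an integral operator on $L^2(\mu)$.

The Hilbert--Schmidt norm of this operator is the norm of its kernel in $L^2(\mu\otimes\mu)$. By the triangle inequality, $0\le G(y,z)\le\min\{d(o,y),d(o,z)\}$. Hence
$$ \|G\|^2\le\sum_{y,z}d(o,y)\,d(o,z)\,\mu(y)\mu(z)\le16\;. $$
Also $0\le E(y,z;\mu)\le1$, and so
$$ \|E(\cdot,\cdot\,;\mu)\|^2\le\sum_{y,z}E(y,z;\mu)\,\mu(y)\mu(z)=E(\mu)\le\varepsilon\;. $$
It follows that $\|K\|^2\le k$.

If the Hessian is negative semidefinite on a subspace of dimension $m$, then $K$ has at least $m$ eigenvalues which are at most $-1$, by the minimax principle. The squares of all eigenvalues add up to $\|K\|^2$. Therefore $m\le k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{postnikov}]
We may assume that $X$ is not a point. Let $\nu$ be the uniform measure on $V$, and put
$$ \iota_\theta(x)=(1-\theta)x+\theta\nu\qquad(x\in X)\;. $$
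By Lemma \ref{sublevel} and uniform continuity, there exists $\eta>0$ such that $\Phi\circ\iota_\theta\le2\ell+1/4$ for $0\le\theta\le\eta$. The compact set $\iota_\eta(X)$ lies in the interior of $\cP$. On the interior we consider the function
$$ \Psi(\mu)=\Phi(\mu)-t\sum_y\log\mu(y)+\sum_yw(y)\mu(y)\;. $$
Here $t>0$ is chosen so small that the middle term, which is nonnegative, is at most $1/4$ on $\iota_\eta(X)$. By Sard's theorem, we can then choose $w$ with $|w(y)|\le1/4$ so that $\Psi$ is a Morse function. Let $a$ be a regular value of $\Psi$ with $2\ell+3/4<a<2\ell+1$, and put
$$ Y=\{\,\mu\mid\Psi(\mu)\le a\,\}\;. $$

The set $Y$ is compact, since $\Psi$ tends to infinity at the boundary of $\cP$. It contains $\iota_\eta(X)$. On $Y$ we have $\Phi\le2\ell+5/4\le3\ell$. So $Y\subseteq\cP_\varepsilon$, by Lemma \ref{sublevel}.

The difference $\Psi-\Phi$ is convex. By Proposition \ref{index}, every critical point of $\Psi$ in $Y$ has index at most $k$. Therefore $Y$ is homotopy equivalent to a finite CW complex of dimension at most $k$, see \cite[\S3]{Milnor}.

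The homotopy $\iota_\theta$ takes its values in $\cP_\varepsilon$, again by Lemma \ref{sublevel}. Together with Lemma \ref{retraction}, this shows that the composition
$$ X\xrightarrow{\ \iota_\eta\ }Y\subseteq\cP_\varepsilon\longrightarrow P_qX $$
is homotopic to $\pi_q$. Finally, $\ell\le3\log D$, and hence $k\le C_q\log^2D$.
\end{proof}

\section{Triangulations of manifolds}

\paragraph{Fundamental groups and cup products}
Following \cite{Gromov1983}, a connected complex is called \emph{$n$-essential} if the map to the classifying space of its fundamental group cannot be deformed into the $(n-1)$-skeleton. Real projective $n$-space, lens spaces of dimension $n$ with nontrivial fundamental group, and closed aspherical $n$-manifolds are $n$-essential.

\begin{corollary}\label{manifolds}
Let $X$ be a finite connected complex of degree at most $D$.
\begin{itemize}
\item[i)] If $X$ is $n$-essential, then $D\ge\exp(c\sqrt n)$.
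\item[ii)] Assume that a product of cohomology classes of degrees at most $q$, with coefficients in some ring, is a nonzero class of degree $n$. Then $D\ge\exp(c_q\sqrt n)$, where $c_q>0$ depends only on $q$.
\end{itemize}
\end{corollary}
\begin{proof}
For i) we apply Theorem \ref{postnikov} with $q=1$. By cellular approximation, the classifying map can be deformed into the skeleton of dimension $\lfloor C_1\log^2D\rfloor$. Hence $n\le C_1\log^2D$.

For ii) we note that $\pi_q$ induces an isomorphism on cohomology in degrees at most $q$. So the product is pulled back from $P_qX$, and therefore from a complex of dimension at most $C_q\log^2D$. Since it is nonzero, $n\le C_q\log^2D$.
\end{proof}

\begin{corollary}
Every triangulation of a closed connected symplectic $2n$-manifold, in particular of $\bbC P^n$, has a vertex with at least $\exp(c\sqrt n)$ neighbours.
\end{corollary}
\begin{proof}
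The $n$-th power of the symplectic class is nonzero.
\end{proof}

Thus no polynomial in the dimension bounds the degree needed to triangulate closed smooth manifolds, even simply connected ones.

\paragraph{Sharpness}
By \cite{AAK}, $\bbR P^n$ has a triangulation with $\exp(O(\sqrt n\log n))$ vertices. Its degree is smaller than this number. Combining this with Corollary \ref{manifolds}, we obtain:

\begin{corollary}
Let $D(n)$ be the least degree of a triangulation of $\bbR P^n$, where the number of vertices is not restricted. Then, for $n\ge2$,
$$ c\sqrt n\;\le\;\log D(n)\;\le\;C\sqrt n\,\log n\;. $$
\end{corollary}

\begin{remark}
The same triangulations show that the dimension in Theorem \ref{postnikov} cannot be lowered by more than a factor of order $(\log\log D)^2$. For topological expanders the precise growth of the least degree remains open.
\end{remark}

\begin{thebibliography}{99}

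\bibitem{AAK} K. Adiprasito, S. Avvakumov, R. Karasev, \emph{A subexponential size $\bbR P^n$}, Combinatorica 42 (2022).

\bibitem{AS} N. Alon, J. Spencer, \emph{The Probabilistic Method}, 4th edition, Wiley, 2016.

\bibitem{AF} A. Andreotti, T. Frankel, \emph{The Lefschetz theorem on hyperplane sections}, Ann. of Math. 69 (1959).

\bibitem{AM} P. Arnoux, A. Marin, \emph{The K\"uhnel triangulation of the complex projective plane from the view point of complex crystallography, II}, Mem. Fac. Sci. Kyushu Univ. Ser. A 45 (1991).

\bibitem{ABHK} S. Avvakumov, A. Balitskiy, A. Hubard, R. Karasev, \emph{Systolic inequalities for the number of vertices}, arXiv:2106.10429.

\bibitem{BCG} G. Besson, G. Courtois, S. Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. 5 (1995).

\bibitem{CT} D. Cooper, W. Thurston, \emph{Triangulating 3-manifolds using 5 vertex link types}, Topology 27 (1988).

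\bibitem{DH} Y. Dikstein, M. Hopkins, \emph{Chernoff bounds and reverse hypercontractivity on HDX}, arXiv:2404.10961.

\bibitem{DKW} D. Dotterrer, T. Kaufman, U. Wagner, \emph{On expansion and topological overlap}, Geom. Dedicata 195 (2018).

\bibitem{EK} S. Evra, T. Kaufman, \emph{Bounded degree cosystolic expanders of every dimension}, Proc. STOC 2016.

\bibitem{FHMNV} F. Frick, K. Hosseini, E. Myzelev, A. Narnapatti, A. Vasileuski, \emph{Superpolynomial lower bounds for vertex numbers of real projective space triangulations via a topological Figiel--Lindenstrauss--Milman theorem}, preprint, 2026.

\bibitem{Gromov1982} M. Gromov, \emph{Volume and bounded cohomology}, Publ. Math. IH\'ES 56 (1982).

\bibitem{Gromov1983} M. Gromov, \emph{Filling Riemannian manifolds}, J. Differential Geom. 18 (1983).

\bibitem{Gromov2010} M. Gromov, \emph{Singularities, expanders and topology of maps. Part 2}, Geom. Funct. Anal. 20 (2010).

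\bibitem{Guth} L. Guth, \emph{Systolic inequalities and minimal hypersurfaces}, Geom. Funct. Anal. 19 (2010).

\bibitem{Hoeffding} W. Hoeffding, \emph{Probability inequalities for sums of bounded random variables}, J. Amer. Statist. Assoc. 58 (1963).

\bibitem{JKM} V. Jain, F. Koehler, E. Mossel, \emph{The mean-field approximation: information inequalities, algorithms, and complexity}, Proc. COLT 2018.

\bibitem{KKL} T. Kaufman, D. Kazhdan, A. Lubotzky, \emph{Isoperimetric inequalities for Ramanujan complexes and topological expanders}, Geom. Funct. Anal. 26 (2016).

\bibitem{LS} N. Linial, M. Saks, \emph{Low diameter graph decompositions}, Combinatorica 13 (1993).

\bibitem{Lubotzky} A. Lubotzky, \emph{High dimensional expanders}, arXiv:1712.02526.

\bibitem{MPX} G. Miller, R. Peng, S. C. Xu, \emph{Parallel graph decompositions using random shifts}, Proc. SPAA 2013.

\bibitem{Milnor} J. Milnor, \emph{Morse Theory}, Princeton University Press, 1963.

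\bibitem{Papasoglu} P. Papasoglu, \emph{Uryson width and volume}, Geom. Funct. Anal. 30 (2020).

\bibitem{Pisier} G. Pisier, \emph{Remarques sur un r\'esultat non publi\'e de B. Maurey}, S\'eminaire d'Analyse Fonctionnelle 1980--1981, \'Ecole Polytechnique.

\end{thebibliography}

\end{document}
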